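# Contractions, Removals and How to Certify k-Connectivity in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt showed that construction sequences of 3-connected graphs can be computed in linear time, and obtained linear-time certifying tests for 3-vertex- and 3-edge-connectivity. We give linear-time certifying tests, again based on construction sequences, for every fixed $k$. The certificates have size $O(k^2n)$, and an elementary checker verifies them in time $O(m+k^2n)$. The same sequences show that $k$-vertex-connectivity can be certified locally with $O_k(\log n)$ bits per vertex. This is optimal for $k\ge3$ and answers a question of Bousquet, Feuilloley and Pierron.

## 1. Introduction

A certifying algorithm returns, with its answer, a proof that is easy to check. A small separator proves that a graph is not $k$-connected. The difficulty is to prove that it is. Throughout, $k\ge2$, input graphs are simple unless stated otherwise, and $n$ and $m$ count vertices and edges. Time and size are measured on a word RAM.

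### Previous results

- Schmidt [1] computes the Tutte and Barnette–Grünbaum sequences of a 3-connected graph in time $O(n+m)$. Mehlhorn, Neumann and Schmidt [2] do the same for Mader's sequence of a 3-edge-connected graph. I know of no linear-time certifying algorithm for any $k\ge4$.
- Korhonen [3] *decides* $k$-vertex- and $k$-edge-connectivity in time $k^{O(k^2)}n+O(m)$. His algorithm gives no easily checked proof of a positive answer.
- For vertex connectivity, Linial, Lovász and Wigderson [4] give a randomized certifying algorithm with superquadratic running time. The layering lemma of Ghosh and Shah [5] gives proofs of size $k^2n\log^{O(1)}n$.
- For edge connectivity, Edmonds' branchings are certificates of size $O(kn)$, but the known algorithms for finding them lose logarithmic factors [6].
- In the distributed setting, Bousquet, Feuilloley and Pierron [7] certify $k$-vertex-connectivity with $O(\log n)$-bit labels for $k\le3$. They ask whether this is possible for $k\ge4$ (their Open Question 58). Chang, Lee and Tsai [8] prove a lower bound $\Omega((\log n)/k)$ for $k\ge3$. Their upper bound is $\tilde O_k(\sqrt n)$, and for $k\ge5$ it assumes the Itai–Zehavi conjecture.

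### New results

Tutte's sequence has no literal analogue for large $k$. For $k\ge6$, no bounded number of contractions always leads to a smaller $k$-connected graph (Kriesell, see [9]). We therefore work with graphs that have terminals.

A *pair* $(H,T)$ is a graph $H$ with a nonempty independent set $T$ of *terminals*. It is *robust* if $T$ lies in one component of $H-X$ for every set $X$ of fewer than $k$ nonterminals. This is $k$-element-connectivity.

A *fan* from $v$ to a set $U\not\ni v$ is a list of $k$ paths from $v$ to $U$ that have no inner vertex in $U$ and pairwise share no inner vertex. A one-edge path may be repeated. The fan is *strict* if its $k$ ends are distinct. Its *size* is the total length of its paths.

We use three operations on pairs. Loops and parallel edges are kept until they are removed.

- **Removal.** Delete an edge or an isolated nonterminal.
- **Contraction.** Contract an edge between two nonterminals.
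- **Cloning.** Given a terminal $t$ and a fan from $t$ to $T-t$ whose paths have length at most 4, replace $t$ by $k$ nonterminals. Each gets a copy of the edges of $t$.

A *reduction sequence* is a sequence of these operations that ends with a single vertex. Read backwards, it constructs the pair. Let $d(T)$ be the sum of the degrees of the terminals.

**Theorem 1.** A pair is robust if and only if it has a reduction sequence, and then every pair in the sequence is robust. For a robust pair, a reduction sequence can be computed deterministically in time $k^{O(k^2)}n+O(m)$. Its size and its checking time are $O(n+m+k\,d(T))$.

**Theorem 2.** There is a deterministic algorithm that, given a graph with $n>k$, runs in time $k^{O(k^2)}n+O(m)$ and returns either a separator of size less than $k$ or a certificate of $k$-connectivity. The certificate has size $O(k^2n)$ and can be checked in time $O(m+k^2n)$. The same holds for $k$-edge-connectivity of multigraphs.

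**Theorem 3.** For every fixed $k$, $k$-vertex-connectivity has a local certification scheme with $O(\log n)$ bits per vertex.

Theorem 2 extends Schmidt's certification theorem from $k=3$ to all $k$, within the time bound of Korhonen's decision algorithm. For $k=3$ our sequences differ from Schmidt's. The algorithm uses Korhonen's as a subroutine, but the checker does not. No decision algorithm with running time $O(m+k^{O(1)}n)$ is known to me, so the checker's bound cannot be obtained by simply solving the problem again.

**Sources of ideas.** Replacing a terminal by a gadget of nonterminals is due to Chekuri and Korula [10]. The existence part of Theorem 1 is close to the hypergraph construction of Bérczi et al. [11] and to its proof in [12], which uses a monotonicity argument dual to the one ending Section 3. What is new in Theorem 1 is the running time. Dynamic programming over unbreakable bags goes back to Cygan et al. [13]. The distinction between a large matching and many redundant vertices follows Bodlaender and Korhonen (see [3]). Choosing terminal sets so that one of them avoids the separator is an idea of Chuzhoy and Khanna [14]. Section 6 uses colour coding [15].

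## 2. Tools

We use the following published results.

**(NI)** (Nagamochi and Ibaraki [16].) Given $h$, one can find in time $O(n+m)$ a spanning subgraph with at most $hn$ edges in which the ends of every omitted edge are joined by $h$ internally disjoint paths. For multigraphs the same holds with edge-disjoint paths.

**(K1)** (Korhonen [3].) In time $h^{O(h^2)}n+O(m)$ one can compute a tree decomposition with two properties. Adjacent bags share fewer than $h$ vertices. For every bag $B$ and every separation $(V_1,V_2)$ with $|V_1\cap V_2|<h$, we have $\min_i|V_i\cap B|<h$.

**(K2)** (Korhonen [3].) In the same time one can find a vertex separator of size less than $h$, if one exists. The same holds for a set of fewer than $h$ edges and nonterminals that separates a given terminal set.

A *split* of a graph with terminals labels each vertex $L$, $S$ or $R$, so that no edge joins $L$ to $R$ and no terminal is labelled $S$. We use the same letters for the three classes.

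**Lemma 4.** If an operation turns $(H,T)$ into a robust pair, then $(H,T)$ is robust. Cloning also preserves robustness.

*Proof.* Let $X$ be a set of fewer than $k$ nonterminals of $H$. For a removal the claim is clear. After a contraction, paths avoiding the image of $X$ lift to paths avoiding $X$. After cloning $t$, mapping the clones back to $t$ shows that $T-t$ lies in one component of $H-X$. Some path of the fan avoids $X$, so $t$ lies in that component too.

Conversely, a set of fewer than $k$ vertices misses some clone, and that clone can take the place of $t$ in any path. ∎

**Lemma 5** (Hind and Oellermann [17]). If $(H,T)$ is robust and $e=uv$ joins two nonterminals, then $H-e$ or $H/e$ is robust.

*Proof.* Suppose neither is. Then $H-e$ has a split $(L,S,R)$ with $|S|\le k-1$, and $H$ has a split $(L',S',R')$ with $|S'|\le k$ and $u,v\in S'$. Each of $L,R,L',R'$ contains a terminal. After possibly swapping $L'$ and $R'$, both $L\cap L'$ and $R\cap R'$ contain terminals.

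Neither of these two sets contains an end of $e$. Their neighbourhoods in $H$ therefore lie in
$$(S\cap L')\cup(S\cap S')\cup(L\cap S')\quad\text{and}\quad(S\cap R')\cup(S\cap S')\cup(R\cap S').$$
Both neighbourhoods separate $T$, and their sizes sum to at most $|S|+|S'|<2k$. This contradicts robustness. ∎

## 3. Reducing a whole matching in linear time

Put $q=2k$, $\varepsilon=1/(320k^4)$ and $\Delta=4k/\varepsilon$. A vertex is *low* if its degree in $H$ is at most $\Delta$.

**Lemma 6.** Let $(H,T)$ be robust with $|T|\ge2$, where $H$ is simple and connected, with $N$ vertices and at most $kN$ edges. Let $M$ be a matching on low nonterminals. In time $k^{O(k^2)}N$ one can find $A\subseteq M$ such that contracting $A$ and deleting $M\setminus A$ leaves a robust pair.

We grow $A$ greedily, keeping $H/A$ robust. A separator of size less than $k$ in any contraction by part of $M$ comes from at most $q$ vertices of $H$. So one decomposition of $H$ serves for all the tests. The graph $H$ stays fixed throughout this section.

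### 3.1 The tree

Apply (K1) with $h=q+1$ and root the decomposition. A vertex is *forgotten* at the topmost node whose bag contains it. Assign each edge to the lower of the two nodes at which its ends are forgotten. That node's bag contains both ends.

We build a new rooted tree $\mathcal T$ whose leaves are the edges of $H$. Each node $y$ has a *boundary* $\sigma_y\subseteq V(H)$. The boundary of a leaf consists of its two ends. The *bag* of an inner node is the union of the boundaries of its children.

Process the old nodes $x$ bottom-up. At $x$ we hold a list of roots of partial trees: the edges assigned to $x$, and the roots passed up by the children of $x$.

1. While two roots have the same boundary, give them a new parent with that boundary.
2. Consider the roots whose boundary contains a vertex forgotten at $x$. Relate two of them if they share such a vertex, and take the transitive closure. Give each class a new parent, whose boundary is its bag minus the vertices forgotten at $x$.
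3. Repeat step 1 and pass the remaining roots up.

The boundaries passed up are distinct subsets of the intersection of two adjacent old bags, so there are at most $2^q$ of them. At the old root a single tree remains. Each new inner node has two children or forgets a vertex, so $\mathcal T$ has $O(kN)$ nodes. With radix sorting, the construction takes time $k^{O(k^2)}N$.

Let $E_y$ be the set of edges at the leaves below $y$. The tree has these properties.

- **(T1)** $|\sigma_y|\le q$, and $\sigma_y$ contains every vertex that has edges both inside and outside $E_y$.
- **(T2)** Every vertex of $\sigma_y$ has an edge in $E_y$. Any two vertices of $\sigma_y$ are joined by a path in $E_y$ with no inner vertex in $\sigma_y$.
- **(T3)** No three children of a node have the same boundary.
- **(T4)** For every bag $B$ and every split of $H$ with $|S|\le q$, we have $|B\setminus R|\le q$ or $|B\setminus L|\le q$.

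For (T1), a vertex leaves a boundary only in step 2, when all its edges are collected below one node. Property (T2) follows by induction. In step 2 we concatenate paths along a chain of related roots, and all inner vertices of the resulting walk have been forgotten. Step 1 gives (T3). Every new bag lies in an old bag, which gives (T4).

The tree edge above $y$ defines two *regions*: the subgraphs formed by $E_y$ and by $E(H)\setminus E_y$, each together with the vertices of $\sigma_y$. For either region $Z$, put $\partial Z=\sigma_y$. The other vertices of $Z$ are *interior*, and all their edges lie in $Z$.

Let $x$ be an inner node with bag $B$. The *pieces* at $x$ are the regions on the far side of the tree edges at $x$. They partition $E(H)$ and have disjoint interiors. Each meets $B$ exactly in its boundary.

Let $\Gamma_x$ be the graph on $B$ in which the boundary of each piece is a clique. A vertex of $B$ is *light* at $x$ if its degree in $\Gamma_x$ is at most $q(\Delta+q+2)$. By (T3), a light vertex lies in $k^{O(k)}$ pieces. In time $k^{O(1)}N$ we precompute all graphs $\Gamma_x$, the pieces containing each bag vertex, and the number of interior terminals of each region.

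**Claim A.** Every low vertex of $B$ is light. If a split of $H$ has $|S|\le q$ and $|B\setminus R|\le q$, then every vertex of $L\cap B$ is light.

*Proof.* By (T2), a low vertex lies in at most $\Delta$ child pieces, and there is at most one other piece.

A vertex $v\in L\cap B$ has at most $q$ neighbours in $\Gamma_x$ outside $R$. By (T2), a child piece whose boundary contains both $v$ and a vertex of $R$ has an interior vertex in $S$. There are at most $q$ such pieces, so $v$ has at most $(q+1)q$ neighbours in $R$. ∎

### 3.2 Tables

For the current set $A$, the *cost* of a split $\varphi$ on a region $Z$ is
$$c_Z(\varphi)=|(S\cap V(Z))\setminus\partial Z|-|\{e\in A\cap E(Z): e\subseteq S\}|.$$

A vertex with label $\lambda\in\{L,R\}$ is *anchored in $Z$* if it has a path in $Z$ to $\partial Z$ whose vertices all have label $\lambda$, except that the last may instead be a low vertex of $S$.

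A *table* for $Z$ assigns a value $\tau_Z(\psi,F)\in\mathbb Z\cup\{\infty\}$ to each labelling $\psi$ of $\partial Z$ and each $F\subseteq\{L,R\}$. It must satisfy two conditions.

- **Soundness.** If $\tau_Z(\psi,F)$ is finite, some split of $Z$ extends $\psi$, costs at most $\tau_Z(\psi,F)$, and has a terminal of each label in $F$.
- **Completeness.** Let $\varphi$ be a split of the whole graph $H$ with $|S|\le q$. Suppose that for each $\lambda\in F$ some terminal labelled $\lambda$ is anchored in $Z$. Then $\tau_Z(\varphi|_{\partial Z},F)\le c_Z(\varphi)$.

These conditions depend on $A$ only through $A\cap E(Z)$. A table for a single edge is found by enumeration.

**Claim B.** Let $H/A$ be robust and let $e=uv\in M\setminus A$. Let $Z=H-e$ be the region opposite the leaf $e$. Then $H/(A+e)$ fails to be robust if and only if $\tau_Z((S,S),\{L,R\})\le k-2$.

*Proof.* A split of $Z$ with $u,v\in S$ is a split of $H$, and the image of its class $S$ in $H/(A+e)$ has $c_Z+1$ vertices. So soundness gives the "if" direction.

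Conversely, suppose a set $X$ of fewer than $k$ nonterminals separates $T$ in $H/(A+e)$. Let $S$ be its preimage, so $|S|\le q$. Let $D$ be any component of $H-S$ that contains a terminal. The image of its neighbourhood $N(D)$ has at least $k$ vertices in $H/A$, but fewer than $k$ in $H/(A+e)$. Hence $u,v\in N(D)$.

Label one such component $L$ and the rest of $H-S$ with $R$. Since $u$ is low, terminals of both labels are anchored in $Z$. By completeness, the table entry is at most $|X|-1\le k-2$. ∎

**Claim C.** Let $P_0$ be a piece at an inner node $x$, and let $Z$ be the region opposite $P_0$. Given tables for the other pieces at $x$, a table for $Z$ can be computed in time $k^{O(k^2)}$, however large the bag $B$ is.

*Proof.* Put $\sigma=\partial Z$. In this proof, "piece" means a piece other than $P_0$. Every split $\varphi$ of $Z$ satisfies
$$c_Z(\varphi)=|(S\cap B)\setminus\sigma|+\sum_P c_P(\varphi).\tag{1}$$

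*The computation.* Consider the paths of $\Gamma_x$ that start in $\sigma$, have at most $q$ vertices, and have only light vertices except possibly the last. Let $W$ be the set of their last vertices. Then $|W|=k^{O(k)}$, and $W$ can be found in that time.

An *$R$-candidate* is a labelling $\beta$ of $B$ such that:

- at most $q$ vertices are not labelled $R$, and they all lie in $W$;
- every vertex labelled $L$ is light;
- no terminal is labelled $S$.

We store it by listing its vertices not labelled $R$. There are $k^{O(k^2)}$ such candidates.

A piece is *touched* if its boundary contains a light vertex not labelled $R$. There are $k^{O(k)}$ touched pieces. Label the interior of every untouched piece $R$. Its boundary has no $L$, so this is a split of that piece with cost at most 0.

For each $\lambda\in F$ choose a *provider*. This is either a touched piece or the bag. The bag may be chosen only if some terminal in $B$, or interior to an untouched piece, has label $\lambda$. The precomputed counts decide this without inspecting the untouched pieces. Let $F_P$ be the set of labels provided by $P$, and form the value
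$$|\beta^{-1}(S)\setminus\sigma|+\sum_{P\text{ touched}}\tau_P(\beta|_{\partial P},F_P).\tag{2}$$

Treat $L$-candidates symmetrically. Let $\tau_Z(\psi,F)$ be the minimum of (2) over all candidates extending $\psi$ and all choices of providers. This takes time $k^{O(k^2)}$. Soundness follows from (1) by gluing the splits of the pieces.

*Completeness.* Let $\varphi$ and $F$ be as in the definition. By (T4) and symmetry, assume $|B\setminus R|\le q$. Modify $\varphi$ in two steps.

1. Relabel as $R$ every $L$-vertex of $Z$ that is not anchored in $Z$.
2. Relabel as $R$ every interior $S$-vertex of $Z$ that now has no neighbour in $L$.

Unanchored $L$-vertices are interior, and their $L$-neighbours are also unanchored. So the result is still a split of $H$. The labels on $\sigma$ are unchanged, anchored vertices stay anchored, and neither $S$ nor $B\setminus R$ grows. The cost does not increase, because $A$ is a matching. We may therefore replace $\varphi$ by the result.

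We show that $\varphi|_B$ is an $R$-candidate. Its $L$-vertices are light by Claim A. Let $w\in B\setminus R$. If $w\in\sigma$, then $w\in W$. Otherwise $w$ is an anchored $L$-vertex or a neighbour of one. So $Z$ has a path from $\sigma$ to $w$ whose other vertices are in $L$ or are low vertices of $S$. At most $q$ vertices of this path lie in $B$. Consecutive ones are adjacent in $\Gamma_x$, and all but $w$ are light by Claim A. Thus $w\in W$.

Next, an interior vertex of a piece $P$ that is anchored in $Z$ is also anchored in $P$: stop its path at the first vertex of $\partial P$. If the label is $L$, that first vertex is light and not labelled $R$, so $P$ is touched. Hence an untouched piece contains no $L$-vertex, and by step 2 no interior $S$-vertex. It also contains no edge of $A$ with both ends in $S$, since those ends would be low boundary vertices. So every untouched piece has its interior labelled $R$ and has cost 0.

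Finally, for each $\lambda\in F$ take an anchored terminal with that label. If it is interior to a touched piece, let that piece provide $\lambda$. Otherwise the bag can provide it. By (1) and the completeness of the given tables, the value (2) is at most $c_Z(\varphi)$. ∎

### 3.3 Proof of Lemma 6

Start with $A=\emptyset$. Compute bottom-up a table for the lower region of every tree edge. Then walk around $\mathcal T$ from the root, crossing each tree edge twice. We maintain, for every tree edge, a table for the region on the side away from the current node.

A move requires one new table. It comes from Claim C, or from enumeration when we leave a leaf. At a leaf $e\in M$, use Claim B to test whether $H/(A+e)$ is robust, and if so add $e$ to $A$. No maintained region contains $e$ at that moment, so all maintained tables stay valid. The walk takes time $k^{O(k^2)}N$.

At the end $H/A$ is robust. Delete the edges of $M\setminus A$ one at a time. Contracting such an edge destroyed robustness when it was tested. By Lemma 4, this remains true after further contractions and deletions. By Lemma 5, each deletion therefore preserves robustness. ∎

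## 4. Proof of Theorem 1

By Lemma 4, every pair in a reduction sequence is robust. We now compute a sequence for a robust pair.

### 4.1 One round

While $|T|\ge2$, perform the following round. First *clean up*: delete loops, parallel edges and components without terminals, and apply (NI) with $h=k$. The pair stays robust. It now has $N$ vertices and at most $kN$ edges.

Let $M$ be a maximal matching of $H-T$. Put $Q=V(M)$, $U=T\cup Q$ and $Y=V(H)\setminus U$. All neighbours of vertices of $Y$ lie in $U$.

**Case 1: $|M|\ge\varepsilon N$.** At most $2kN/\Delta=\varepsilon N/2$ vertices are not low. Apply Lemma 6 to the at least $\varepsilon N/2$ edges of $M$ that have two low ends.

**Case 2: $|M|<\varepsilon N$ and $|U|\le N/(20k^3)$.** Let $Y'$ be the set of vertices of $Y$ with degree at most $4k$. Then $|Y'|\ge N/2-|U|$. Form the simple graph $J$ on $U$ in which two vertices are adjacent if they have a common neighbour in $Y'$, called a *witness*. Apply (NI) to $J$ with $h=4k^2$, obtaining $J'$.

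For each edge of $J'$ keep $k$ witnesses, or all of them if there are fewer. Delete the rest of $Y'$. The number of deleted vertices is at least
$$N/2-|U|-4k^3|U|\ge N/4.$$

To prove robustness, let $X$ be a set of fewer than $k$ remaining nonterminals. It suffices to connect any two neighbours $a,b\notin X$ of a deleted vertex, in the new graph and avoiding $X$.

If $ab\in E(J')$, then $k$ witnesses were kept, and one avoids $X$. Otherwise $J'$ has $4k^2$ internally disjoint $a$–$b$ paths, each of length at least 2. The set $(X\cap U)\cup N_H(X\cap Y')$ has fewer than $4k^2$ vertices, so one of these paths has no inner vertex in it. Each edge of that path has an inner vertex as an end, so its kept witnesses avoid $X$. This gives the required connection.

**Case 3: $|M|<\varepsilon N$ and $|U|>N/(20k^3)$.** Then $|Q|<N/(160k^4)$ and $|T|>N/(40k^3)$.

A nonterminal is *private* to $t$ if $t$ is its only terminal neighbour. Let $Y_t$ be the set of vertices of $Y$ private to $t$. A vertex $w\in Q$ *sees* $t$ if it has a neighbour in $Y_t$. Call $t$ *bad* if some $w\in Q$ is private to $t$, or if some $w\in Q$ sees $t$ and sees at most $k$ terminals. There are at most $(k+1)|Q|<|T|/2$ bad terminals. The others are *good*.

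Let $t$ be good and put $D=\{t\}\cup Y_t$. The set $N(D)$ consists of nonterminals and separates $t$ from $T-t$. By robustness and Menger's theorem, there is a strict fan from $t$ to $N(D)$. Its paths have length at most 2, because $Y_t$ is independent. Extend each path from its end $w$ as follows.

- If $w$ is adjacent to $t$, then $w$ is not private to $t$. Append an edge to another terminal.
- Otherwise $w\in Q$ sees $t$, and hence sees at least $k$ other terminals. Choose one, $t'$, not yet used in an extension of this kind for $t$. Append a path $w\,y\,t'$ with $y\in Y_{t'}$.

The vertices $y$ are distinct and lie outside $D\cup N(D)$. So we obtain a fan from $t$ to $T-t$ with paths of length at most 4. The sets of edges meeting $D$ are disjoint for different $t$, so augmenting paths find all these fans in time $k^{O(1)}N$.

Draw an arc from each good terminal to the ends of its fan. Out-degrees are at most $k$, so the underlying graph can be $(2k+1)$-coloured in linear time. Some colour class contains a set $I$ of at least $|T|/(4k+2)$ good terminals. No fan from $I$ ends in $I$, so we can clone all of $I$. By Lemma 4 the result is robust.

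When only one terminal remains, remove everything else.

### 4.2 Time, size and checking

Give weight $k+1$ to each terminal and to each edge at a terminal. Give weight 1 to all other vertices and edges. Every operation lowers the total weight $\Phi$ by at least 1.

After a clean-up, $N\le\Phi\le(k+1)^2N$. Each case performs $\Omega(N/k^4)$ operations, so each round multiplies $\Phi$ by at most $1-\Omega(k^{-6})$. The first clean-up takes time $O(n+m)$. Each case, with the following clean-up, takes time $k^{O(k^2)}N$. Summing the geometric series gives $k^{O(k^2)}n+O(m)$.

The degree of a terminal never increases. Hence only $O(n+m+k\,d(T))$ vertices and edges ever occur, and each fan has size at most $4k$. This proves the size bound.

For checking, call the original nonterminals and the clones *atoms*. Each edge records the atom or terminal at each end, and a copied edge inherits its far end. Every nonterminal that ever occurs is a set of atoms, and these sets form a laminar family. The certificate numbers the atoms so that all these sets are intervals.

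An incidence test is then two comparisons, and a contraction merges two adjacent intervals. The checker keeps the current intervals and edges, the degrees, and the edge lists of the terminals. It checks a removal or contraction in time $O(1)$, and the cloning of $t$ in time $O(k\deg t)$. ∎

## 5. Proof of Theorem 2

Negative answers come from (K2).

For edge connectivity, apply (NI) with $h=k$, subdivide every edge, and take the original vertices as terminals. This pair has size $O(kn)$, and it is robust exactly when the input is $k$-edge-connected. Theorem 1 gives the result. The rest of this section treats vertex connectivity.

### 5.1 The certificate

The certificate names a spanning subgraph $G$ of the input with at most $kn$ edges. Within $G$ it gives:

1. disjoint sets $C_1,\dots,C_k$;
2. for each $i$, a maximal independent subset $T_i$ of $C_i$ and a reduction sequence for $(G,T_i)$;
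3. a set $U$ and a strict fan to $U$ from every vertex outside $U$;
4. for each $i$, a fan to $C_i$ from every vertex of $U\setminus C_i$.

*This proves $k$-connectivity.* Let $|X|<k$, and choose $i$ with $X\cap C_i=\emptyset$. By item 2, $T_i$ lies in one component of $G-X$, and hence so does $C_i$. By item 4, that component contains $U\setminus X$. By item 3, it contains every other vertex of $G-X$.

A fan can be checked in time linear in its size. Since $\sum_i d(T_i)\le2kn$, the sequences in item 2 have total size and checking time $O(k^2n)$.

If the input is $k$-connected, (NI) gives a $k$-connected $G$. Every pair $(G,T_i)$ is then robust, and Theorem 1 supplies item 2. It remains to find nonempty sets $C_i$, a set $U$, and fans of total size $O(k^2n)$.

### 5.2 Short fans

By graph search, greedily choose a maximal family of disjoint connected $k$-vertex sets, called *clusters*. The other vertices are *leftover*. Each component of the graph they induce has fewer than $k$ vertices.

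Colour each cluster bijectively with $1,\dots,k$, and let $C_i^0$ be the set of cluster vertices of colour $i$. Fix one cluster $K$ and put $U^0=C_1^0\cup K$.

**Lemma 7.** In total time $2^{O(k^2)}n$ one can find a strict fan to $U^0$ from every $v\notin U^0$, and a fan to $C_i^0$ from every $v\notin C_i^0$, for all $i$. Each fan has size $O(k^3)$ and contains $O(k^2)$ cluster vertices.

*Proof.* Group the leftover components by their neighbourhoods, using radix sort. Keep $k$ components from each group, or all if there are fewer, and discard the others. While treating the vertices $v$ of a discarded component, put that component back temporarily.

The resulting graph stays connected after deleting any set $X$ of fewer than $k$ vertices. Indeed, a path through a discarded component can be rerouted through a kept component of the same group that avoids $X$. Since $|U^0|\ge k$ and $C_i^0\ne\emptyset$, the required fans exist in this graph by Menger's theorem.

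We find a fan by $k$ augmentations from $v$. The target vertices are sinks, with capacity 1 for a strict fan and unbounded capacity otherwise. All other vertices except $v$ have capacity 1. Every cluster contains a target.

We maintain a union $O$ of clusters that contains all cluster vertices used by the flow. Initially $O$ is the cluster of $v$, if there is one, and is empty otherwise. Each augmentation adds at most one cluster, so $|O|\le k(k+1)$. After each augmentation we discard flow cycles. Between cluster vertices a flow path stays in one leftover component. So the flow meets $O(k^2)$ such components and has size $O(k^3)$.

To augment, search the residual network from $v$, and stop on first reaching one of the following:

- (a) a target in $O$ with spare capacity;
- (b) a cluster vertex outside $O$;
- (c) a leftover component that contains neither $v$ nor flow, and has a neighbour outside $O$.

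One of these occurs, because an augmenting path exists. In case (c), continue through the component to that neighbour. In cases (b) and (c), continue inside the new cluster, which carries no flow, until the first target. Add this cluster to $O$.

Before stopping, the search visits only $O$, the $O(k^2)$ components that contain $v$ or flow, and at most $k2^{|O|}$ kept components whose neighbours all lie in $O$. That is $2^{O(k^2)}$ vertices. Since the graph is simple, the search scans $2^{O(k^2)}$ edges. Testing (c) requires reading at most $|O|+1$ entries of the component's stored neighbourhood. ∎

Now colour each leftover vertex independently and uniformly from $1,\dots,k$. Let $C_i$ be the set of all vertices of colour $i$, and put $U=C_1\cup K$. For items 3 and 4, take the fans of Lemma 7 and cut each path at its first vertex in the enlarged target set. Strict fans stay strict.

A cut path has at most $k$ leftover vertices after its start, in expectation. So each cut fan has expected size $O(k^2)$, independently of the colour of its start. The contributions are as follows.

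- Item 3 has at most $n$ fans.
- Since $\mathbb E|C_1|=n/k$, item 4 has at most $n$ fans starting in $C_1$, in expectation.
- At most $k^2$ fans start in $K$, and each has size $O(n)$.

The expected total size is therefore $O(k^2n)$.

This total is a sum of indicator variables, one for each edge of each precomputed path. Each depends on $O(k^3)$ colours. Given any partial colouring, its expectation is a product of factors from $\{0,1,1/k,1-1/k\}$. The method of conditional expectations thus finds a colouring of total size $O(k^2n)$ deterministically, in time $k^{O(1)}n$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

We use the model of [8]. The graph $G$ is connected, and its vertices have distinct $O(\log n)$-bit identifiers. A prover labels the vertices. Each vertex sees its identifier, its label and its neighbours' labels, and accepts or rejects. Some labelling must make all vertices accept if and only if $G$ is $k$-connected.

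### 6.1 The verifier

Each vertex checks that its degree is at least $k$, so $n>k$. Its label contains a colour, and the colours define disjoint sets $C_1,\dots,C_k$. For each $C=C_i$ the labels also specify:

- a root identifier and a number $\ell$ of *levels*, on which neighbours must agree;
- a *rank* in $\{1,\dots,\ell+1\}$ for each vertex, where only the vertex with the root identifier may have rank $\ell+1$;
- for each level $j\le\ell$ and *channel* $c\le k$, a vertex set $V_{j,c}$ and a *potential* for each of its members. Potentials are pairs of integers, ordered lexicographically.

Each vertex stores its own rank, memberships and potentials. The vertices check three conditions.

- **(V1)** For each $j$, a vertex outside $C$ lies in at most one of $V_{j,1},\dots,V_{j,k}$.
- **(V2)** A vertex of rank $j\le\ell$ has a neighbour in each of $V_{j,1},\dots,V_{j,k}$.
- **(V3)** Each member of $V_{j,c}$ either lies in $C$ and has rank greater than $j$, or has a neighbour in $V_{j,c}$ with smaller potential.

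Suppose all vertices accept, and let $|X|<k$. Choose $C=C_i$ disjoint from $X$. Let $v\notin X$ have rank $j\le\ell$. By (V1), some $V_{j,c}$ avoids $X$. By (V2) and (V3), $v$ reaches a vertex of higher rank in $G-X$. Repeating this, every vertex of $G-X$ reaches the root. So $G$ is $k$-connected.

### 6.2 The labels

Let $G$ be $k$-connected, and take $C=C_i$ and $T=T_i$ from Section 5. An assignment of channels to vertices *serves* a fan if, for each $c$, all inner vertices of its $c$-th path get channel $c$. We create three groups of levels, in increasing order.

**Vertices outside $C$.** By Lemma 7, each has a fan to $C$ of size at most $s=O(k^3)$. A uniformly random assignment of channels to $V(G)\setminus C$ serves this fan with probability at least $k^{-s}$. So some $O(k^s\log n)$ assignments together serve all these fans.

Make each assignment a level. Give each vertex outside $C$, as its rank, a level that serves its fan. Let $V_{j,c}$ consist of $C$ and the vertices of channel $c$ that reach $C$ within $s$ steps through channel $c$. The potential is $(\text{that distance},0)$. Conditions (V1)–(V3) hold on these levels.

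**Vertices of $C\setminus T$.** Give them one common level $j$ as their rank. Put $V_{j,c}=T$ for all $c$, with potentials $(0,0)$.

**Vertices of $T$.** Run the algorithm of Section 4 on $(G,T)$ with one change. In Case 3 each fan has at most $3k$ inner vertices. So some assignment of channels to the current nonterminals serves the fans of at least $k^{-3k}|I|$ terminals of $I$. Fix such an assignment, and clone only those terminals. The weight $\Phi$ still falls by a factor depending only on $k$, so there are $O_k(\log n)$ rounds.

Each Case 3 round becomes a level, which is the rank of the terminals cloned in it. The last terminal is the root.

Each atom has a *host* in $G$: itself, or the terminal it was cloned from. A vertex outside $T$ hosts one atom, and a vertex of $T$ hosts at most $k$. The recorded ends of any edge correspond to adjacent vertices of $G$. The edges contracted during the whole sequence form a forest on the atoms. Root this forest once. At all times, every nonterminal is a subtree of it.

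Consider level $j$ and the graph just before its clonings. Call the terminals of rank greater than $j$ *survivors*, and put them in every $V_{j,c}$ with potential $(0,0)$.

For a nonterminal $z$ of channel $c$, let $d(z)$ be its distance to a survivor through nonterminals of channel $c$. Suppose $d(z)\le3$. Let $a_z$ be the atom of $z$ on the first edge of a shortest such path. Give each atom $a$ of $z$ the potential
$$\begin{cases}(2d(z)-1,\ -\operatorname{depth}(a))&\text{if $a$ is $a_z$ or an ancestor of $a_z$,}\\(2d(z),\ \operatorname{depth}(a))&\text{otherwise.}\end{cases}$$
Put the hosts of these atoms in $V_{j,c}$. A vertex that hosts several of them takes the least of their potentials.

Each of these atoms has a neighbour of smaller potential in the same channel:

- For $a_z$, it is the other end of the chosen edge, which is a survivor or lies in a nonterminal with smaller $d$.
- For a proper ancestor of $a_z$, it is its child towards $a_z$.
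- For any other atom, it is its parent. The parent lies in $z$, because the top atom of $z$ is $a_z$ or an ancestor of $a_z$.

This gives (V3). Condition (V1) holds because a vertex outside $C$ hosts only one atom. Condition (V2) holds because the fans of the cloned terminals are served, have paths of length at most 4, and end at survivors.

**Label size.** For each of the $k$ sets $C_i$, a vertex stores the root identifier, $\ell$, its rank, and the depths of its at most $k$ atoms. This takes $O_k(\log n)$ bits. For each level and channel it needs only $O_k(1)$ further bits. These record membership, the first coordinate of the potential, and whether the second coordinate is 0 or plus or minus one of the stored depths. There are $O_k(\log n)$ levels, so the total is $O_k(\log n)$ bits. ∎

With the lower bound of [8], the optimal label size is $\Theta_k(\log n)$ for every $k\ge3$.

## References

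1. J. M. Schmidt. Contractions, removals and how to certify 3-connectivity in linear time. arXiv:1011.6187; journal version in *SIAM J. Comput.* 42 (2013).
2. K. Mehlhorn, A. Neumann, J. M. Schmidt. Certifying 3-edge-connectivity. arXiv:1211.6553.
3. T. Korhonen. Linear-time algorithms for k-edge-connected components, k-lean tree decompositions, and more. STOC 2025; arXiv:2411.02658.
4. N. Linial, L. Lovász, A. Wigderson. Rubber bands, convex embeddings and graph connectivity. *Combinatorica* 8 (1988).
5. P. Ghosh, V. Shah. New lower bounds in Merlin-Arthur communication and graph streaming verification. arXiv:2401.06378.
6. A. Bhalgat, R. Hariharan, T. Kavitha, D. Panigrahi. Fast edge splitting and Edmonds' arborescence construction for unweighted graphs. SODA 2008.
7. N. Bousquet, L. Feuilloley, T. Pierron. Local certification of graph decompositions and applications to minor-free classes. *J. Parallel Distrib. Comput.* (2024).
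8. Y.-J. Chang, Y.-X. Lee, M.-T. Tsai. Local certification of vertex and edge connectivity. arXiv:2607.13677.
9. M. Kriesell. Minimal connectivity. arXiv:1101.2357.
10. C. Chekuri, N. Korula. A graph reduction step preserving element-connectivity and applications. arXiv:0902.2795.
11. K. Bérczi, K. Chandrasekaran, T. Király, S. Kulkarni. Splitting-off in hypergraphs. ICALP 2024; arXiv:2307.08555.
12. K. Chandrasekaran, C. Chekuri, S. Kulkarni. Hypergraph splitting-off via element-connectivity preserving reductions. arXiv:2508.18637.
13. M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Minimum bisection is fixed-parameter tractable. *SIAM J. Comput.* 48 (2019).
14. J. Chuzhoy, S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. FOCS 2009.
15. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42 (1995).
16. H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse k-connected spanning subgraph of a k-connected graph. *Algorithmica* 7 (1992).
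17. H. R. Hind, O. Oellermann. Menger-type results for three or more vertices. *Congr. Numer.* 113 (1996).
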